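\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}
\title{Completeness of spectral invariants on non-positively curved K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove two completeness theorems for spectral invariants on tori and other closed K\"ahler manifolds of non-positive curvature. First, every action selector with a product formula determines a unique prime field or Morava $K$-theory. It is dominated by the corresponding spectral invariant, and equals it on Hamiltonians supported in a ball. Second, the spectral invariant over the sphere spectrum computes exactly the one-sided Hofer growth of every Hamiltonian diffeomorphism, and the Hofer growth of every autonomous flow, after stabilization by closed tori.
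\end{abstract}

\tableofcontents

\section{Introduction and results.}
Much of quantitative Hamiltonian dynamics rests on {\it action selectors}, which choose, continuously in a Hamiltonian, the action of one of its periodic orbits. The main examples are the spectral invariants of Viterbo \cite{Vit} and Schwarz \cite{Sch}, and one of their main uses is to bound Hofer's norm from below. We address two questions about them.

The first is whether other selectors exist. Humili\`ere, Le Roux and Seyfaddini \cite{HLS} showed that a few formal properties determine the spectral invariant of autonomous Hamiltonians on aspherical surfaces. Abbondandolo, Haug and Schlenk \cite{AHS} built a selector without homology and asked whether it is the usual one. Ganor and Tanny \cite{GT} compared the two on Hamiltonians with disjoint supports, and proved that spectral invariants are local.

The second is whether the lower bounds are sharp. Here one has to turn an algebraic inequality into an actual short Hamiltonian path.

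Both of our answers come from one construction. After coupling the manifold to a symplectic vector space, a Hamiltonian can be deformed monotonically to a function of finitely many variables, with an arbitrarily small increase of its spectral invariant. Such functions are governed by stable homotopy theory.

\subsection{Results.}
Let $\cN$ be the class of closed connected symplectic manifolds that admit a K\"ahler metric of non-positive sectional curvature. It contains all linear tori, surfaces of positive genus and compact ball quotients, and it is closed under products. Its members are aspherical.

A {\it prime field} is one of the homology theories $H\mathbb Q$, $H\mathbb F_p$, or the Morava $K$-theory $K(p,n)$, where $p$ is a prime and $1\le n<\infty$. If $E$ is a prime field or the sphere spectrum $\Sp$, Viterbo's construction gives a spectral invariant $c_E(H)$ of the fundamental class, for every Hamiltonian $H$ on $M\in\cN$. We recall it in Section~\ref{sec:gf}.

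\subsubsection{Classification of action selectors.}
\begin{defin}
A {\it multiplicative action selector} assigns a number $c(H)$ to each Hamiltonian on each $M\in\cN$, invariantly under symplectomorphisms, such that:
\begin{enumerate}
\item (spectrality) $c(H)$ is the action of a contractible 1-periodic orbit of $H$;
\item (stability) $\int_0^1\min(F_t-G_t)\,dt\le c(F)-c(G)\le\int_0^1\max(F_t-G_t)\,dt$;
\item (normalization) if $g\in C^\infty(M)$, then $c(\eps g)=\eps\max g$ for small $\eps>0$;
\item (product formula) $c(F\oplus G)=c(F)+c(G)$ on $M\times M'$.
\end{enumerate}
\end{defin}
Floer's spectral invariant over any field is an example, see \cite{Sch,EP}.

\begin{thm}\label{thm:class}
For every multiplicative action selector $c$ there is a unique prime field $K$ such that
\[
c(H)\le c_K(H)\quad\text{for every Hamiltonian $H$ on every $M\in\cN$.}
\]
Equality holds whenever $H$ is supported in a symplectically embedded star-shaped domain. Conversely, every $c_K$ is a multiplicative action selector, and no two of them are comparable.
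\end{thm}

Thus the maximal multiplicative selectors are in bijection with the prime fields, although the axioms do not mention homology. We do not claim equality for all $H$, since local coefficient systems on $M$ provide further candidates for selectors.

\subsubsection{Hofer growth.}
For a Hamiltonian diffeomorphism $\varphi$, denote Hofer's norm by $\rho(\varphi)$. Its one-sided version \cite{McD2} is
$\rho^+(\varphi)=\inf\int_0^1\max H_t\,dt$, where the infimum is over zero-mean Hamiltonians generating $\varphi$. We write $c_\Sp(\varphi)=c_\Sp(H)$ for any such $H$. Define the stabilized growth rates
\[
\rho_{st}(\varphi)=\inf_T\lim_{k\to\infty}\frac{\rho(\varphi^k\times\id_T)}k,\qquad
\rho^+_{st}(\varphi)=\inf_T\lim_{k\to\infty}\frac{\rho^+(\varphi^k\times\id_T)}k,
\]
where $T$ ranges over products of symplectic 2-tori. All these norms are taken on closed manifolds.

\begin{thm}\label{thm:hofer}
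For every Hamiltonian diffeomorphism $\varphi$ of $M\in\cN$,
\[
\rho^+_{st}(\varphi)=\lim_{k\to\infty}\frac{\max\{0,c_\Sp(\varphi^k)\}}k.
\]
If $\varphi$ is autonomous, then moreover $\rho_{st}(\varphi)=\rho_{st}^+(\varphi)+\rho_{st}^+(\varphi^{-1})$.
\end{thm}

The term $0$ comes from the mean value, which is a Calabi-type obstruction. The theorem says that after stabilization the mean value and $c_\Sp$ are the only obstructions. For Cartesian powers of a torus, no extra factor is needed.

\begin{thm}\label{thm:powers}
If $M$ is a linear symplectic torus, the maps $\varphi^{\times k}=\varphi\times\dots\times\varphi$ of $M^k$ satisfy
\[
\lim_{k\to\infty}\frac{\rho^+(\varphi^{\times k})}k=\lim_{k\to\infty}\frac{\max\{0,c_\Sp(\varphi^{\times k})\}}k.
\]
\end{thm}

We leave open the two-sided formula for non-autonomous maps, and the case of general symplectically aspherical manifolds. Apart from asphericity, the curvature assumption is used only through Proposition~\ref{pro:kahler}.

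\subsection{The main tool: Extended Hamiltonians.}
\begin{defin}
An {\it extended Hamiltonian} on a closed symplectic manifold $M$ consists of a symplectic vector space $V$, transverse Lagrangian subspaces $V_0,V_1$, and a Hamiltonian $F$ on $M\times V$ whose gradient along $V$ is bounded. A {\it chord} is a trajectory $\gamma:[0,1]\to M\times V$ of $F$ from $M\times V_0$ to $M\times V_1$. A smooth path $F^s$ with a uniform gradient bound is {\it monotone} if
\[
\int_0^1\partial_sF^s(\gamma(t),t)\,dt\ge0\quad\text{for every chord $\gamma$ of $F^s$.}
\]
It is {\it neutral} if equality always holds.
\end{defin}

Let $\preceq$ be the preorder generated by monotone paths, where we identify linearly isomorphic data and allow adding or removing a summand of $(V,V_0,V_1)$ on which $F$ does not depend. We write $F\sim G$ if $F\preceq G\preceq F$.

Ordinary Hamiltonians are the case $V=0$. A {\it fiber function} is a function $f:\R^d\to\R$ with $\nabla(f-Q)$ bounded for some non-degenerate quadratic form $Q$. We regard it as the extended Hamiltonian $f-Q$ on $V=T^*\R^d$, with $V_0$ the graph of $dQ$ and $V_1$ the zero section. Its chords in $V$ correspond to the critical points of $f$.

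\begin{thm}\label{thm:tool}
Let $H$ be a Hamiltonian on $M\in\cN$ and let $a>c_E(H)$. Then $H\preceq f$ for a fiber function $f$ with $c_E(f)<a$. If $E=\Sp$, then $H\preceq a$.
\end{thm}

Theorem~\ref{thm:class} follows by extending a selector to extended Hamiltonians and classifying its restriction to fiber functions. Theorems~\ref{thm:hofer} and~\ref{thm:powers} follow by replacing $V$ with a closed torus.

\subsection{Related works.}
Kawamoto and Shelukhin \cite{KS} showed that spectral invariants depend on the coefficients, and suggested looking for quantitative uses of Floer homotopy theory. Floer theory with Morava $K$-theory coefficients is due to Abouzaid and Blumberg \cite{AB}. Sun's arithmetic invariants \cite{Sun} interpolate between characteristics, but their values need not be actions. Stable homotopy invariants and the classification of generating functions are studied in \cite{TT,CS}.

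Exact computations of Hofer's norm or of its growth include the $C^1$-local result of Bialy and Polterovich \cite{BP}, and autonomous flows on open surfaces \cite{PS,MZ}. The Calabi invariant is known to separate Hofer's norm from the spectral norm \cite{Ost,SV}. On the sphere there are many further obstructions \cite{CHS}, so some stabilization is to be expected in a statement like Theorem~\ref{thm:hofer}.

Encoding a family of Hamiltonian flows by its moment map, as in Section~\ref{sec:lift}, is an idea that appears in Tamarkin's work \cite{Tam}. Section~\ref{sec:hofer} uses the commutator estimate of Eliashberg and Polterovich \cite{ElP}, and the suspension of Hamiltonian loops as in \cite{EP}. The appendix follows McDuff \cite{McD1}.

\subsection*{Structure of the paper.}
Section~\ref{sec:prelim} collects preliminaries. Sections~\ref{sec:compare} and~\ref{sec:lift} prove Theorem~\ref{thm:tool}. Section~\ref{sec:class} proves Theorem~\ref{thm:class}, and Section~\ref{sec:hofer} proves Theorems~\ref{thm:hofer} and~\ref{thm:powers}. These last two sections are independent of each other.

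\section{Preliminaries.}\label{sec:prelim}
We use $\omega(X_H,\cdot)=-dH$ and $\mathcal A_H(x)=\int H\,dt-\int\bar x^*\omega$. On a cotangent bundle, the flow of a function $g$ on the base is translation by $t\,dg$. Hamiltonians are concatenated and reparametrized in time without comment. On any Euclidean space, $\chi_r(y)=\chi(y/r)$, where $\chi$ is a bump function equal to $1$ on the unit ball.

\subsection{Hamiltonians and their order.}
For a closed connected symplectic manifold $P$, put $\cG(P)=\widetilde{\mathrm{Ham}}(P)\times\R$. A Hamiltonian defines an element $[H]\in\cG(P)$, consisting of the class of its flow and its space-time mean $\langle H\rangle$. For autonomous $g$, constants included, we write $e^g=[g]$. We regard elements of $\cG(P)$ also as elements of $\cG(P\times P')$.

Write $u\le v$ if $uv^{-1}=[H]$ for some $H\le0$. This relation is transitive and bi-invariant, and $F\le G$ implies $[F]\le[G]$. Set $\|u\|=\inf_{[H]=u}\int\max|H_t|\,dt$. Then $u\le e^a$ for all $a>\|u\|$, and
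\begin{equation}\label{eq:basic}
\|e^{-(f+g)}e^fe^g\|\le\max|\{f,g\}|,\qquad \|uvu^{-1}v^{-1}\|\le4\|w\|.
\end{equation}
The second inequality holds when $u,v$ are generated by Hamiltonians supported in a set displaced by $w$, see \cite{ElP}.

For a smooth family $F^s$, define $\dot F_s$ by
\begin{equation}\label{eq:var}
\dot F_s(\gamma(1))=\int_0^1\partial_sF^s(\gamma(t),t)\,dt\quad\text{for all trajectories $\gamma$ of $F^s$.}
\end{equation}
The Hamiltonian $\dot F$ generates the path $s\mapsto[F^s][F^0]^{-1}$. The same integral is the derivative of the action along a family of contractible periodic orbits.

The action spectrum is compact and nowhere dense \cite{Sch}. Hence a selector is constant along any deformation during which it stays in a fixed part of the spectrum. We call such deformations {\it isospectral}.

\begin{lemma}\label{lem:mono}
Let $c$ satisfy spectrality and stability. Suppose that $\dot F_s\ge0$ on the contractible periodic orbits whose action lies in an open interval containing all $c(F^s)$. Then $c(F^0)\le c(F^1)$.
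\end{lemma}
\begin{proof}
Add $\eps s$ to make the inequality strict. Perturb the family so that the pairs ($s$, periodic orbit) form a compact 1-manifold. Near almost every $s$, the Lipschitz function $c(F^s)$ selects among finitely many smooth branches of positive slope. So it increases. Now let the perturbations tend to zero.
\end{proof}

\subsection{Stable homotopy theory.}
A prime field $K$ is complex orientable, its coefficients form a graded field, and it satisfies the K\"unneth formula. A map is {\it $K$-null} if it induces zero in $K$-homology. We use two theorems.
\begin{itemize}
\item {\it Nilpotence} \cite[Theorem 3]{HS}. If a map $f$ out of a finite spectrum is $K$-null for all prime fields $K$, then $f^{\wedge k}=0$ for some $k$.
\item {\it Separation} \cite{Mit,HS}. For two distinct prime fields there is a finite spectrum which is acyclic for exactly one of them.
\end{itemize}
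The first is stated $p$-locally in \cite{HS}. That version gives, for each $p$, an integer prime to $p$ which kills a power of $f$. Finitely many of these integers have greatest common divisor $1$, which gives our version.

\subsection{Generating functions and spectral invariants.}\label{sec:gf}
A {\it generating function} over $M$ is a function $S(z,\xi)$ on $M\times\R^d$ with $\partial_\xi(S-Q)$ bounded for a non-degenerate quadratic form $Q(\xi)$. Its {\it index} is that of $Q$. It generates the set of points $(z,\partial_zS)\in T^*M$ with $\partial_\xi S=0$. Fiber functions are the case where $M$ is a point.

A path $S_s$, with $Q_s$ varying smoothly and a uniform gradient bound, is {\it monotone} if $\partial_sS_s\ge0$ wherever $\partial_\xi S_s=0$. It is {\it neutral} if equality holds there. Let $\lesssim$ be the preorder generated by monotone paths, linear changes of $\xi$, and adding or removing quadratic forms in new variables. We record two facts.
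\begin{itemize}
\item For large $r$, replacing $S$ by $Q+\chi_r(\xi)(S-Q)$ is a neutral deformation. So we may assume that $S-Q$ has compact support. Along a path we may also make $Q_s$ constant, by linear changes of $\xi$.
\item If $S\le S'$ pointwise and the indices agree, then $S\lesssim S'$ by linear interpolation. Indeed $Q\le Q'$, so each intermediate form is negative on the negative space of $Q'$ and positive on the positive space of $Q$. It is therefore non-degenerate.
\end{itemize}

Embed $M\subset\R^D$ with normal bundle $\nu$. Write $S^a=\{S<a\}$, and let $S^{\pm\infty}$ denote this set for $\pm a$ large. For a pair of spaces over $M$, let $(A,B)^\nu$ be its relative Thom space. If $S$ has index $i$, then $(S^\infty,S^{-\infty})^\nu\simeq M^\nu\wedge S^i$ carries the Pontryagin--Thom class. Set
\[
c_E(S)=\inf\{a:\text{this class vanishes in }E_*\big((S^\infty,S^a)^\nu\big)\}.
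\]
This is a critical value of $S$. For a prime field $K$, the bundle $\nu$ is $K$-orientable, since it is stably complex. By the Thom isomorphism and Poincar\'e duality, $c_K(S)$ is the level at which $K_*(S^a,S^{-\infty})\to K_*(S^\infty,S^{-\infty})$ becomes onto.

For a fiber function $f$ of index $i$ and a regular value $a$, the triple $(f^\infty,f^a,f^{-\infty})$ gives, after $i$ desuspensions, a cofiber sequence of finite spectra
\[
X(f,a)\xrightarrow{\ \alpha(f,a)\ }\Sp\xrightarrow{\ \eta(f,a)\ }Y(f,a).
\]
For $i\ge1$, the map $\eta(f,a)$ is the stable class of the {\it linking sphere} $S^{i-1}\to f^a$, which is a large sphere in the negative space of $Q$.

Let $W$ be the space of homotopy classes of paths in $M$ with fixed ends, with the form $\Omega=\omega_{\rm end}-\omega_{\rm start}$. Let $\Delta\subset W$ consist of the constant paths. For $M\in\cN$, Proposition~\ref{pro:kahler} identifies $(W,\Delta)$ with $T^*M$ and its zero section. The trajectories of $H$ on $[0,t]$ form a Lagrangian $L_t\subset W$. By Sikorav's theorem \cite{Sik,Th}, the $L_t$ are generated by a path $S_t$ with $S_0$ quadratic. We normalize it by
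\begin{equation}\label{eq:HJ}
\partial_tS_t=H_t\circ\mathrm{end}\quad\text{on }L_t.
\end{equation}
Put $S_H=S_1$ and $c_E(H)=c_E(S_H)$. For ordinary homology, see \cite{MO} for the relation to Floer theory, which we shall not use.

The standard properties \cite{Vit} hold with their usual proofs. The critical values of $S_H$ are the actions of $H$, and $c_E$ satisfies spectrality, stability and normalization. The K\"unneth formula gives the product formula for $c_K$.

The choices do not matter. The function $S_H$ is unique up to stabilization and fiberwise diffeomorphism \cite{Th}, and these change the Pontryagin--Thom class by a unit of the stable cohomotopy ring of $M$. Two identifications of $W$ with $T^*M$ are joined, by conjugating with dilations, through symplectomorphisms fixing $\Delta$. This deformation is isospectral. So $c_K$ is a multiplicative action selector. For zero-mean $H$, the Lagrangian $L_1$ and the action spectrum depend only on the time-one map \cite{Sch}, and hence so does $c_E(H)$.

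Finally, the top cell of a torus $T$ splits off stably. Therefore
\begin{equation}\label{eq:lower}
\max\{0,c_\Sp(\varphi)\}=\max\{0,c_\Sp(\varphi\times\id_T)\}\le\rho^+(\varphi\times\id_T).
\end{equation}

\section{Comparing generating functions.}\label{sec:compare}
We first remove the dependence on $M$. We then turn stable maps between sublevel sets into inequalities between functions.

\begin{lemma}\label{lem:reduce}
If $a>c_E(S)$ and $\delta>0$, then $S\lesssim f+\delta$ for a fiber function $f$ with $c_E(f)\le a$.
\end{lemma}
\begin{proof}
Let $\pi:\mathcal T\to M$ be a tubular neighborhood of radius $\tau$ in $\R^D$. Extend $(S-Q)(\pi(y),\xi)$ to a compactly supported function $R$ on $\R^D\times\R^d$. Choose $b:\R^D\to[0,\infty)$ equal to $\mathrm{dist}(\cdot,M)^2$ on $\mathcal T$, at least $\tau^2$ outside $\mathcal T$, and equal to $|y|^2$ near infinity. Put
\[
f(y,\xi)=Q(\xi)+R(y,\xi)-\Lambda b(y).
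\]
Fix $A$ above $a$, above $\max R$ and above the critical values of $S$. Take $\Lambda$ with $A-\Lambda\tau^2<a$. Inclusion then defines a map of pairs
\[
(\mathcal T,\partial\mathcal T)\times_M(S^A,S^a)\to(\R^{D+d},f^a).
\]
The negative space of $f$ lies in $f^a$ over the complement of $\mathcal T$. So $\eta(f,a)$ is the image of the Pontryagin--Thom class under this map, and $c_E(f)\le a$.

For large $\Lambda'$ we have $S(z,\xi)-\Lambda'|y-z|^2\le f(y,\xi)+\delta$, and both sides have the same index. The neutral path $S(z,\xi)-\Lambda'|y-sz|^2$ joins the left side to a stabilization of $S$.
\end{proof}

For a fiber function $f$ and a compactly supported diffeomorphism $\theta$ of $\R$, set $f_\theta=f+\chi_r\cdot(\theta\circ f-f)$ with $r$ large. It has the same critical points as $f$, and the critical values are moved by $\theta$.

\begin{lemma}\label{lem:compare}
Let $0$ be a regular value of fiber functions $f$ and $g$, and suppose that $\eta(g,0)$ factors through $\eta(f,0)$. For all $t<0<\delta$ there is $\theta$ with $\theta(t)\le\delta$ and $g\lesssim f_\theta+\delta$.
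\end{lemma}
\begin{proof}
Adding a negative square suspends a sublevel set together with its linking sphere. By Freudenthal's theorem we may thus assume that $f$ and $g$ have the same index, and that there is a map $u_0:f^0\to g^0$ preserving the linking spheres up to homotopy. We may also assume that both functions have the form $-|v|^2+|w|^2$ outside a compact set.

Let $\ell(v,w)=(2v,0)$. Outside a large ball, $f^0$ retracts to its linking sphere, so there $u_0$ is homotopic to $\ell$ as a map into $g^0$. Fix $t<t'<0$. Using this homotopy and smoothing, we obtain a smooth map $u$ between the domains of $f$ and $g$ with
\[
g\circ u<0\ \text{ on }\{f\le t'\},\qquad u=\ell\ \text{ outside a ball }B.
\]
Enlarge $B$ so that $f(\xi)-g(u(\xi))\ge|\xi|^2$ outside $B$. Choose $\theta\ge\id$ with $\theta\circ f\ge0$ on $B$, with $\theta(t)\le\delta$, and with $\theta(t')\ge\max_Bg\circ u$. Then $f_\theta\ge g\circ u$ everywhere, and for small $\eps$,
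\[
f_\theta(\xi)+\delta\ge g(u(\xi))+2\eps(1+|\xi|^2).
\]
Since $\nabla g$ and $u$ grow at most linearly, for large $\Lambda$ we get
\begin{equation}\label{eq:pointwise}
g(\zeta)+\eps|\xi|^2\le f_\theta(\xi)+\delta+\Lambda|\zeta-u(\xi)|^2.
\end{equation}

Replace $u(\xi)$ by $\tilde u=\ell(\xi)+\chi_{r'}(\zeta)(u(\xi)-\ell(\xi))$ with $r'$ large. This makes the right side a fiber function. It preserves (\ref{eq:pointwise}), because the change occurs where $\xi\in B$ and $|\zeta|\ge r'$, and there the last term dominates. The two sides have the same index. The left side is a stabilization of $g$. Replacing $\tilde u$ by $s\tilde u$ joins the right side to a stabilization of $f_\theta+\delta$. This path is neutral, since $\zeta=s\tilde u$ at its critical points.
\end{proof}

\section{Lifting generating functions to extended Hamiltonians.}\label{sec:lift}
A generating function moves $\Delta$ by a Hamiltonian flow on $W$, which usually does not come from a flow on $M$. To realize it on $M$, we exhibit a large part of $W$ as a symplectic reduction of a vector space. The main point is an estimate which does not depend on the dimension of that space.

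Fix $L>0$, and consider generating functions for which $R=S-Q$ and $\partial_zR$ are bounded by $L$. Each of our arguments involves finitely many paths. After cutting off, a single $L$ serves for all of them, so we suppress it from the notation.

\begin{prop}\label{pro:lift}
To each $S$ one can assign an extended Hamiltonian $\widehat S$ on $M$, well defined up to $\sim$, with the following properties.
\begin{enumerate}
\item The chords of $\widehat S$ correspond bijectively to the points where $\partial_\xi S=0$. The $M$-component of such a chord represents $(z,\partial_zS)\in W$.
\item Paths lift to paths, and $S\lesssim S'$ implies $\widehat S\preceq\widehat{S'}$.
\item $\widehat0\sim0$, and $\widehat{S\oplus f}\sim\widehat S\oplus f$ for every fiber function $f$.
\item $\widehat{S_H}\sim H$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $X=(\R^D)^N$ with the norm $\|v\|^2=\frac1N\sum|v_j|^2$. Use this inner product to write points of $T^*X$ as $(v,\mu)$. On $M\times T^*X$, let $U$ equal $v_j\cdot x$ during the $j$-th time interval of length $1/N$. Its flow keeps $v$ fixed and moves $x\in M\subset\R^D$ along a path $x(t)$. It adds to $\mu$ the vector $m(v,x)$, whose $j$-th entry is the average of $x(t)$ over the $j$-th interval. Set
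\[
\iota(v,x)=(v,-m(v,x))\in T^*X,\qquad \ev(v,x)=[x(\cdot)]\in W.
\]

\noindent\underline{Step 1:} We claim that there is $C$, depending only on $M\subset\R^D$, such that for every $r$, all large $N$, and $\|v\|\le r$,
\begin{equation}\label{eq:lip}
\max_t|x(t)-x'(t)|\le C(1+\|v\|)\,\|m(v,x)-m(v,x')\|.
\end{equation}
The difference $y=x-x'$ satisfies $|\dot y|\le C_1|v_j||y|$ on the $j$-th interval. Let $|y|$ be maximal at $t_0$. By Cauchy--Schwarz, $|y(t)-y(t_0)|\le\frac12|y(t_0)|$ on an interval $J\ni t_0$ of length $c_1(1+\|v\|)^{-2}$. For large $N$, the time intervals contained in $J$ cover half of it. On each of them the average of $y$ has norm at least $\frac12|y(t_0)|$. This proves (\ref{eq:lip}).

Hence $\iota$ embeds $\{\|v\|<r\}\times M$ as a submanifold $Z$, closed in $\{\|v\|<r\}$. The time-one map of $U$ is symplectic and sends $(x,\iota(v,x))$ to $(x(1),v,0)$. So $\iota$ pulls the symplectic form back to $\ev^*\Omega$. For large $N$, varying $x$ and $v_N$ shows that $\ev$ is a submersion, because $|v_N|/N\le r/\sqrt N$. Its fibers have dimension $\dim X-\dim M=\operatorname{codim}Z$. Thus $Z$ is coisotropic, and its characteristic leaves are the components of the fibers of $\ev$.

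\medskip\noindent\underline{Step 2:} View $R(z,\xi)$ as a function on $T^*M\times\R^d$. Cut it off outside the disc bundle of radius $L+1$, to obtain a compactly supported $R'$. Uniformly close paths have close classes in $W$, and $R'$ is bounded. So by (\ref{eq:lip}), the function $R'\circ\ev$ on $Z$ is $C_2(1+\|v\|)$-Lipschitz in $\mu$. Here $C_2$ does not depend on $r$ or $N$. It follows that there is a smooth function $\tilde R$ on $T^*X\times\R^d$, with bounded first derivatives, such that
\begin{equation}\label{eq:adm}
\tilde R|_Z=R'\circ\ev,\qquad\|\partial_\mu\tilde R\|\le C_3(1+\|v\|),
\end{equation}
where $C_3$ is also independent of $r$ and $N$.

To construct $\tilde R$, work over a slightly larger ball. Near $Z$ use the nearest-point projection in each fiber. Away from $Z$ use a mollified Lipschitz extension with the same constant. Patching the two at a small distance from $Z$ multiplies the Lipschitz constant by a universal factor. Finally cut off slowly in $\mu$, and outside the ball in $v$. The construction works with parameters.

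Now fix $r=e^{C_3}$ and then $N$. By (\ref{eq:adm}), trajectories of $\tilde R$ starting at $v=0$ stay in $\{\|v\|<r\}$ up to time one. There the flow preserves $Z$ and covers the flow of $R'$ on $W$.

\medskip\noindent\underline{Step 3:} Cut $U$ off for $\|v\|>r$. Define $\widehat S$ to be $\tilde R$ followed by $U$, with
\[
V=T^*X\times T^*\R^d,\quad V_0=\{v=0\}\times\mathrm{graph}(dQ),\quad V_1=\{\mu=0\}\times\R^d.
\]
Consider a trajectory starting in $\{x\}\times V_0$. It ends at $\mu=0$ exactly when its first stage ends at some $\iota(v,x)$. In that case the whole first stage lies on $Z$. It projects to a trajectory of $R'$ starting on $\Delta$, that is, to $t\mapsto(z,t\,\partial_zR)$. The final momentum in $T^*\R^d$ is $dQ+\partial_\xi R=\partial_\xi S$. This proves (1).

Along a path with constant $Q$, the integral (\ref{eq:var}) over a chord equals $\partial_sS(z,\xi)$. Conditions (\ref{eq:adm}) are convex, and any $R'$ agreeing with $R$ on the disc bundle may be used in them. So different choices are joined by neutral paths. For $S\oplus f$ we may use $\tilde R+f-Q_f$. For $S=0$ we may use $\tilde R=0$, and the path $sU$ is neutral because its chords have $v=0$. This proves (2) and (3).

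For (4), follow $\widehat{S_t}$ by the restriction of $H$ to $[t,1]$. By (1), the integral (\ref{eq:var}) for this path is $\partial_tS_t-H_t\circ\mathrm{end}$, which vanishes by (\ref{eq:HJ}). The path joins $\widehat{S_H}$ to $U$ followed by $H$, and $U$ is removed as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tool}]
The first assertion follows from Lemma~\ref{lem:reduce} and Proposition~\ref{pro:lift}. Let $E=\Sp$, and choose a regular value $a'<a$ with $\eta(f,a')=0$. For a quadratic form $Q$ we have $Y(Q-1,0)=0$. So Lemma~\ref{lem:compare} gives $f-a'\lesssim(Q-1)_\theta+\delta$ with $\theta(-1)\le\delta$. The function $(Q-1)_\theta$ has one critical point. Deforming $\theta$ to the identity, and adding constants to keep the critical value fixed, joins it neutrally to $Q+\theta(-1)$. Hence $f\lesssim a'+2\delta\le a$ for small $\delta$.
\end{proof}

\section{Classification of action selectors.}\label{sec:class}
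Fix a multiplicative action selector $c$.

\subsection{Extending the selector.}
\begin{prop}\label{pro:extend}
The selector $c$ extends to extended Hamiltonians on manifolds of $\cN$, including the point. The extension is continuous along paths, monotone for $\preceq$ and additive under $\oplus$. For a fiber function $f$, the number $c(f)$ is a critical value of $f$.
\end{prop}
\begin{proof}
Call a time-dependent quadratic Hamiltonian $A$ on a symplectic vector space $V'$ {\it maximal} if it is non-degenerate and has the Conley--Zehnder index of $-\eps|y|^2$. A {\it closing of depth $\ell$} is a Hamiltonian $G$ on a product $T$ of 2-tori such that:
\begin{itemize}
\item $G=A$ on an embedded ball of radius $\ell$;
\item all contractible 1-periodic orbits other than the center have action below $-\ell$;
\item $c(G)=0$.
\end{itemize}

\noindent\underline{Step 1:} Closings exist. There is a homotopy $A^\lambda$ of non-degenerate quadratic Hamiltonians from $A$ to $-\eps|y|^2$, see \cite{SZ}. Put $G(y)=A^{\lambda(y)}(y)$, where $\lambda$ passes slowly from $0$ to $1$ as a function of $\log|y|$. If this is slow enough, there is no non-zero 1-periodic orbit, since otherwise rescaling and passing to a limit would give one for some $A^\lambda$. Continue $G$ by a decreasing radial function of small slope until it becomes constant. Dilate, and embed in a large torus.

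The spectrum consists of $0$ and one very negative value. Shrinking the homotopy to its endpoint is isospectral. Scaling the resulting autonomous function towards zero and using normalization gives $c(G)=0$. Note that this $G$ does not depend on $c$.

\medskip\noindent\underline{Step 2:} Let $F$ be a Hamiltonian on $M\times V'$ with bounded gradient along $V'$. The gradients of $\chi_rF$ along $V'$ are bounded uniformly for $r\ge1$. As $A$ is non-degenerate, the periodic orbits of $A+\chi_rF$ lie in a fixed ball. For large $r$ they are those of $A+F$. Define
\[
c(A+F)=c(G+\chi_rF),\qquad \ell\gg r\gg1.
\]
By stability, this number is at least $-\max|\chi_rF|$. It is therefore an action of $A+F$, and changing $r$ is isospectral.

Given two such data, $G\oplus G'$ is a closing of $A\oplus A'$. In $(G+\chi_rF)\oplus(G'+\chi_rF')$, gradually cut off the perturbation outside a much larger ball. An orbit meeting this ball stays in the region where nothing changes. Any other orbit has a component of action below $-\ell$. So the deformation is isospectral, and we get additivity when the product closing is used.

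Apply this to two closings $G,G'$ of the same $A$, with $F'=0$. Rotating the two copies of $V'$ into each other preserves $A\oplus A$, and moves the perturbation isospectrally from the first copy to the second. Hence $c(A+F)$ does not depend on the closing.

\medskip\noindent\underline{Step 3:} Given an extended Hamiltonian, choose coordinates with $V_0=\{q=0\}$ and $V_1=\{p=0\}$. Add variables $a,b$, of the dimension of $q$, with momenta $a^*,b^*$. Concatenate
\[
F,\qquad a\cdot p,\qquad b\cdot q,\qquad\tfrac12(|a^*|^2+|b^*|^2).
\]
A periodic orbit has $a^*=b^*=0$ in the last stage. This forces $p=0$ at the end of the first stage and $q=0$ at its start, and then $a,b$ are determined. So periodic orbits correspond bijectively to chords whose $M$-component closes up. In particular, the quadratic part is non-degenerate. Make it maximal by adding a quadratic Hamiltonian in further variables, and define $c(F)$ by Step 2.

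The added Hamiltonian does not matter: to compare two choices, add the quadratic part of one to the full system for the other, and permute the summands. Additivity follows from Step 2. Since $c(0)=0$, trivial summands of $V$ do not matter, and $c$ is unchanged on ordinary Hamiltonians. Two coordinate systems differ by an element $g$ of a general linear group, and $g\oplus g^{-1}$ is isotopic to the identity, so coordinates do not matter either. Monotonicity follows from Lemma~\ref{lem:mono}.

Finally, let $f=Q+R$ be a fiber function. At the orbit corresponding to a critical point $\xi$, Euler's identity shows that the quadratic part of the action equals $-\frac12dR(\xi)\xi=Q(\xi)$. So the action is $f(\xi)$.
\end{proof}

\subsection{The selector on fiber functions.}
\begin{prop}\label{pro:scalar}
There is a unique prime field $K=K(c)$ with $c(f)=c_K(f)$ for all fiber functions $f$. The invariants $c_K$ are pairwise incomparable on fiber functions.
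\end{prop}
\begin{proof}
\noindent\underline{Step 1:} Every map $\alpha:X\to\Sp$ from a finite spectrum is isomorphic to some $\alpha(f,\frac12)$. Represent $\Sp\to\mathrm{cone}(\alpha)$ by an inclusion of $S^{i-1}$ in a finite complex $Z$. Let $Q=-|v|^2+|w|^2$ on $\R^i\times\R^j$. The region $\{Q\le\frac12,\ |v|\ge1\}$ retracts to the linking sphere and has contractible complement. For large $j$, general position allows us to attach $Z$ to this region along the sphere, inside the complement.

Thickening gives a smooth domain homotopy equivalent to $Z$, equal to $\{Q\le\frac12\}$ near infinity. Choose $f$, equal to $Q$ near infinity, with this domain as the regular sublevel set at $\frac12$. Passing to some $f_\theta$, we may assume that all critical values lie within $\frac18$ of $0$ or $1$. Call such $f$ a {\it model} of $\alpha$.

\medskip\noindent\underline{Step 2:} Deforming $\theta$ to the identity shows that $c(f_\theta)=\theta(c(f))$. Let $a,b$ be regular values of $f,g$, and suppose that $\alpha(f,a)$ factors through $\alpha(g,b)$. Then $\eta(g,b)$ factors through $\eta(f,a)$. Lemma~\ref{lem:compare}, with $t=c(f)-a$, gives
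\[
c(f)<a\ \Longrightarrow\ c(g)<b.
\]
So whether $c(f)<a$ holds depends only on $\alpha(f,a)$. Call the map {\it effective} when it holds. The identity is effective, and:
\begin{enumerate}
\item[(i)] if an effective map factors through $\beta$, then $\beta$ is effective;
\item[(ii)] if $\alpha$ and $\beta$ are effective, then so is $\alpha\wedge\beta$;
\item[(iii)] if $\alpha$ and $\beta$ are ineffective, then so is the fiber of $\Sp\to\mathrm{cone}(\alpha)\wedge\mathrm{cone}(\beta)$.
\end{enumerate}
For (ii) and (iii), take Morse models $f,g$. The cells of $f\oplus g$ are products of cells, filtered by the sum of the critical values. Thus the maps in (ii) and (iii) are $\alpha(f\oplus g,\frac12)$ and $\alpha(f\oplus g,\frac32)$. Both claims now follow from $c(f\oplus g)=c(f)+c(g)$.

\medskip\noindent\underline{Step 3:} Let $\mathcal K$ be the set of prime fields $K$ for which every ineffective map is $K$-null. We claim that, conversely, a map $\alpha$ which is $K$-null for all $K\in\mathcal K$ is ineffective.

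List the ineffective maps, up to isomorphism, as $\alpha_1,\alpha_2,\dots$. Let $\Sp\to B$ be the homotopy colimit of the maps $\Sp\to\mathrm{cone}(\alpha_1)\wedge\dots\wedge\mathrm{cone}(\alpha_j)$. If $K\notin\mathcal K$, then some $\alpha_j$ is onto in $K$-homology, so $\Sp\to B$ is $K$-null. The composition of $\alpha$ with $\Sp\to B$ is therefore null for every prime field.

By the nilpotence theorem, its $k$-th smash power vanishes for some $k$. As its source is finite, $\alpha^{\wedge k}$ already vanishes in a finite smash product of cones of ineffective maps. By (iii) and (i), $\alpha^{\wedge k}$ is ineffective. By (ii), so is $\alpha$. This proves the claim, and taking $\alpha=\id$ shows that $\mathcal K\ne\emptyset$.

\medskip\noindent\underline{Step 4:} Let $K\ne K'$, and let $F$ be a finite spectrum separating them, with dual $F^\vee$. Let $\alpha:F^\vee\wedge F\to\Sp$ be the evaluation, and let $\beta$ be the fiber of the coevaluation $\Sp\to F\wedge F^\vee$. For any prime field, $\alpha$ is null exactly when $F$ is acyclic, and $\beta$ is null exactly when $F$ is not. Hence $\alpha\wedge\beta$ is null for all prime fields, and it is ineffective.

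If both $K$ and $K'$ belonged to $\mathcal K$, then $\alpha$ and $\beta$ would be effective, contradicting (ii). So $\mathcal K$ has one element $K(c)$, and $c(f)=c_{K(c)}(f)$. Models of $\alpha$ and $\beta$ show that $c_K$ and $c_{K'}$ are incomparable.
\end{proof}

\subsection{The selector on Hamiltonians.}
For a generating function $S$, write $c(S)=c(\widehat S)$. By Proposition~\ref{pro:lift}, $c(S_H)=c(H)$.

\begin{lemma}\label{lem:crit}
The number $c(S)$ is a critical value of $S$. If $S$ has no fiber variables, then $c(S)=\max S$.
\end{lemma}
\begin{proof}
Chords with closed contractible $M$-component correspond to critical points of $S$. Consider $\lambda S$ in the form $Q+\lambda R(z,\xi/\sqrt\lambda)$, lifted using $\lambda\tilde R(v,\mu,\xi/\sqrt\lambda)$. By (\ref{eq:var}), the action belonging to a critical point $(z,\xi)$ of $S$ has $\lambda$-derivative $S(z,\xi)$. As $\lambda\to0$, the lift tends in $C^1$ to $U$, whose actions vanish. So this action equals $\lambda S(z,\xi)$. This proves the first claim, and also $c(\lambda S)=\lambda c(S)$.

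If $S$ is a function on $M$ and $\lambda$ is small, then $\lambda S=S_H$ for a Hamiltonian $H=\lambda S+O(\lambda^2)$. Stability and normalization give $c(\lambda S)=\lambda\max S+O(\lambda^2)$.
\end{proof}

\begin{lemma}\label{lem:ball}
If $H$ is supported in an embedded star-shaped domain, then $c(H)\ge c_{K}(H)$ for $K=K(c)$.
\end{lemma}
\begin{proof}
Replacing $H$ by $\lambda^2H(y/\lambda)$ multiplies its spectrum, and hence both selectors, by $\lambda^2$. We may therefore assume that $S=S_H$ generates the zero section, with critical value $0$, over the complement of a small closed ball $B$.

Let $2n=\dim M$. Choose a smooth map $j:\R^{2n}\to M$, constant near infinity, which sends the unit ball diffeomorphically onto a ball $B'$ containing $B$ in its interior. Let $b\ge0$ vanish on the unit ball and equal $|y|^2$ near infinity. Put
\[
f(y,\xi)=S(j(y),\xi)-b(y),\qquad S'_s(z;y,\xi)=f(y,\xi)-\Lambda|z-j(sy)|^2.
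\]
Given $\delta>0$, for large $\Lambda$ and small $\eps$ we have $S_1'\le S(z,\xi)-\eps|y|^2+\delta$. Hence $c(S'_1)\le c(S)+\delta$.

At a critical point of $S_s'$, either $z=j(sy)$ and the value is a critical value of $f$, or $|z-j(sy)|$ is bounded below and the value is very negative. By Lemma~\ref{lem:crit}, $c(S'_0)=c(f)$. So the path is isospectral, and $c(S)\ge c(f)=c_K(f)$.

It remains to see that $c_K(f)\ge c_K(S)$. For a ball $B''\subset B'$, collapsing everything outside $B''$ maps $(f^\infty,f^a)$ to the pair
\[
\big(B''\times\R^d,\ S^a\cup(\partial B''\times\R^d)\big).
\]
We show that the generator has non-zero image when $a<c_K(S)$ and $a\neq0$. If $a<0$, take $B''$ disjoint from $B$. The pair is then equivalent to a sphere, and the image generates its homology. If $a>0$, take $B''=B'$. The pair $(S^\infty,S^a)$ is fiberwise trivial outside $B$. By excision, the image is then the fundamental class in $K_*(S^\infty,S^a)$, which is non-zero.
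\end{proof}

\begin{lemma}\label{lem:realize}
For every fiber function $f$ there are a Hamiltonian $H$ on a torus and $\kappa>0$ such that $c_K(H)=\kappa\,c_K(f)$ for all prime fields $K$.
\end{lemma}
\begin{proof}
Assume that $f$ is defined on $\R^{2m}$ and that $f-Q$ has compact support. On tori we use the linear identification of $W$ with the cotangent bundle. For small $\eps$, the form $\eps Q$ generates a linear symplectic map close to the identity. Complete the corresponding flow to a maximal one by a linear flow on $\R^2$ whose time-one map has no eigenvalue $\pm1$. Let $G$ be a closing, as constructed above, and let $S_0=S_G$.

Then $c_K(S_0)=0$ for all $K$, and $S_0$ has a single critical point with value above $-1$. By the Morse lemma with parameters, near this point
\[
S_0=\eps Q(y')+Q'(y'')+Q''(\xi),\qquad (y',y'')\in\R^{2m}\times\R^2.
\]
Obtain $S$ by adding $\eps\tau^2(f-Q)(y'/\tau)$, multiplied by a fixed bump function of $(y'',\xi)$. For small $\tau$ the fiber-critical set is unchanged. The Hessian along this set changes by $O(\eps)+O(\tau)$, so the Lagrangian remains the graph of a diffeomorphism throughout the linear interpolation. Thus $S=S_H$ for some $H$.

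Let $\kappa=\eps\tau^2$. Near the critical point, $S$ is a stabilization of $\kappa f(\cdot/\tau)$. Choose a small $\delta>0$ with all its new critical values in $(-\delta,\delta)$. For a regular $a$ in this interval, the map $(S^\delta,S^{-\delta})\to(S^\delta,S^a)$ is a suspension of $\eta(\kappa f,a)$.

If this map is $K$-null, every class of $K_*(S^\delta,S^{-\infty})$ comes from $S^a$. Otherwise it is injective in $K$-homology, and every class coming from $S^a$ comes from $S^{-\delta}$. Since $c_K(S_0)=0$, the set $S^\delta$ carries the total homology and $S^{-\delta}$ does not. Hence $c_K(S)=\kappa\,c_K(f)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:class}]
Let $K=K(c)$. If $a>c_K(H)$, then Theorem~\ref{thm:tool} and Propositions~\ref{pro:extend} and~\ref{pro:scalar} give $c(H)\le c(f)=c_K(f)<a$. So $c\le c_K$, and Lemma~\ref{lem:ball} gives the asserted equality.

By Lemma~\ref{lem:realize}, the selectors $c_K$ are pairwise incomparable. Since $c_{K'}\le c_{K(c_{K'})}$, it follows that $K(c_{K'})=K'$. If $c\le c_{K'}$, the same inequality holds for the extensions to fiber functions. Proposition~\ref{pro:scalar} then gives $K'=K(c)$.
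\end{proof}

\section{Hofer growth.}\label{sec:hofer}
Fix a symplectic 2-torus $\Sigma$. Call a function {\it tame} if it is a finite sum of Poisson commuting functions with displaceable supports. We first show that, after stabilization, a tame function costs only its mean. We then transfer a monotone path from $V$ to a power of $\Sigma$, and bound the error by tame functions of small mean.

\subsection{Tame functions.}
\begin{lemma}\label{lem:average}
Let $P$ be closed and connected, let $\psi\in C^\infty(P)$ have zero mean, and let $\Lambda,\eps>0$. There is $C$ with the following property. If $w$ is a function on a closed symplectic manifold $N$, with $|w|\le\Lambda$ and with support displaced by $u\in\cG(N)$, then on $N\times P^k$, for every $k$,
\[
\big\|e^{\sum_jw(y)\psi(z_j)}\big\|\le k\eps+C\|u\|.
\]
\end{lemma}
\begin{proof}
The only signed measures invariant under $\mathrm{Ham}(P)$ are multiples of the volume. By Hahn--Banach, $\psi$ is within $\eps/2\Lambda$ of a finite sum $\sum_i(a_i-a_i\circ\theta_i)$, with $\theta_i$ generated by a Hamiltonian $\Theta_i$. Put
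\[
A_i=\sum_jw(y)a_i(z_j),\qquad A_i'=\sum_jw(y)a_i(\theta_iz_j).
\]
The Poisson brackets of these functions are bounded by $C'k$, with $C'$ independent of $w$. By (\ref{eq:basic}), for an integer $n$ independent of $k$ and $w$, our element is within $k\eps$ of $\big(\prod_ie^{A_i/n}e^{-A_i'/n}\big)^n$.

Let $w'=1$ near the support of $w$, with support still displaced by $u$. Each $e^{A_i/n}e^{-A_i'/n}$ is a commutator of $e^{A_i/n}$ with the inverse of $[\sum_jw'(y)\Theta_i(z_j,t)]$. So its norm is at most $4\|u\|$.
\end{proof}

A {\it sieve} is a function $\sigma:\Sigma\to[0,1]$ supported in the open squares of a fine grid, with $\langle1-\sigma\rangle$ small. Coloring the squares periodically with nine colors gives $\sigma=\sigma_1+\dots+\sigma_9$. The squares of one color are centers of disjoint $3\times3$ blocks. So the support of each $\sigma_i$ is displaced by an element whose norm tends to zero with the mesh.

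\begin{lemma}\label{lem:tame}
If $w$ is tame on a closed connected $N$, then on $N\times\Sigma^k$ we have $\|e^{kw}\|\le k|\langle w\rangle|+o(k)$.
\end{lemma}
\begin{proof}
Let $w=\sum_lw_l$ be the given decomposition, and let $\sigma$ be a sieve. All terms on the right of the following identity commute:
\[
kw=\sum_j\langle w\rangle\sigma(z_j)+\sum_{i,j}(w-\langle w\rangle)\sigma_i(z_j)+k\langle1-\sigma\rangle w+\sum_l\sum_jw_l\,(\langle\sigma\rangle-\sigma(z_j)).
\]
The first term contributes at most $k|\langle w\rangle|$. To each summand of the second, apply Lemma~\ref{lem:average} with $k=1$, with $\psi=w-\langle w\rangle$, and with $\sigma_i$ as the displaceable function. For a suitable sieve, the second and third terms then contribute at most $k\eps$. With this sieve fixed, Lemma~\ref{lem:average} bounds the contribution of the last term by $k\eps+O(1)$.
\end{proof}

\subsection{From a vector space to a torus.}
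\begin{prop}\label{pro:sandwich}
Let $H$ be a Hamiltonian on a closed connected $P$, with $\langle H\rangle\le0$ and $H\preceq0$. For every $\eps>0$ there are tame functions $g,h\ge0$ on some $\Sigma^r$, with means at most $\eps$, such that on $P\times\Sigma^r$,
\[
[H]\le e^{3\eps}e^ge^h.
\]
\end{prop}
\begin{proof}
\noindent\underline{Step 1:} We concentrate $H$ on a set of small volume. The group $\widetilde{\mathrm{Ham}}(P)$ is perfect \cite{Ban}. So $[H]=e^{\langle H\rangle}[H_0]$, where $H_0$ is a concatenation of Hamiltonians and their time reversals that spells a product of commutators. For a sieve $\sigma$, each $[\sigma_i(z)H_0]$ is a product of equally many commutators on $P\times\Sigma$. By (\ref{eq:basic}), $\|[\sigma H_0]\|<\eps$ if the mesh is small.

Apply (\ref{eq:var}) to the family $(\sigma+s(1-\sigma))H_0$, and add the constant $\langle H\rangle-\eps$. We get a Hamiltonian $H'$ on $P'=P\times\Sigma$, depending on $z$ only through $\sigma(z)$, with
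\[
[H']\le[H]\le e^{2\eps}[H'],\qquad H'\le\psi(z):=(1-\sigma(z))\max|H_0|.
\]
We may assume $\langle\psi\rangle<\eps/2$. The first inequality implies $H'\preceq H\preceq0$. So there is a path $F^s$ on $P'\times\R^{2d}$, with $F^0=0$ and $F^1=H'$, such that $\dot F_s\le0$ on chords from $\{q=0\}$ to $\{p=0\}$. The chords lie in a fixed ball, so after cutting off we may assume that $F^s-sH'$ has compact support.

\medskip\noindent\underline{Step 2:} Take two transverse square grids $\Gamma_0,\Gamma_1\subset\Sigma$ with displaceable closed squares. Choose functions $q,p$ on $\Sigma$ with $q|_{\Gamma_0}=0$ and $p|_{\Gamma_1}=0$, which are Darboux coordinates near each point of $\Gamma_0\cap\Gamma_1$. For large $m$, define $\pi:\Sigma^{dm}\to\R^{2d}$ by
\[
q_l=\frac1{\sqrt m}\sum_{i=1}^mq(y_{li}),\qquad p_l=\frac1{\sqrt m}\sum_{i=1}^mp(y_{li}),\qquad l=1,\dots,d.
\]
This map is Poisson wherever all $y_{li}$ are near $\Gamma_0\cap\Gamma_1$.

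Let $d_j:\Sigma\to[0,1]$ be smooth and vanish exactly on $\Gamma_j$. Let $\bar d_j(y)$ be the average of the $d_j(y_{li})$. Fix $\tau>0$ with $2\tau<\min_j\langle d_j\rangle$. Let $\kappa$ be a fixed cutoff function of $\bar d_0+\bar d_1$, equal to $1$ near $0$ and to $0$ beyond $\tau$. On $P'\times\Sigma^{dm}$ set
\[
G^s(x,y,t)=\kappa(y)F^s(x,\pi(y),t)+(1-\kappa(y))\,sH'(x,t).
\]
Then $G^0=0$ and $G^1=H'$. Also $|\dot G_s|\le\Lambda$ with $\Lambda$ independent of $m$, and each $y_{li}$ moves with speed $O(m^{-1/2})$.

Suppose that all $y_{li}$ start on $\Gamma_0$ and end on $\Gamma_1$. For large $m$ they stay near $\Gamma_0\cap\Gamma_1$, where $\kappa=1$ and $\pi$ is Poisson. The trajectory then projects to a chord of $F^s$, so $\dot G_s\le0$ on it. By compactness, there is $\delta>0$ such that $\dot G_s\le\eps$ on every trajectory that starts with all $d_0(y_{li})\le\delta$ and ends with all $d_1(y_{li})\le\delta$.

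\medskip\noindent\underline{Step 3:} Let $\beta:[0,1]\to[0,1]$ vanish near $0$ and equal $1$ on $[\delta,1]$. Put $b_j=1-\prod_{l,i}(1-\beta(d_j(y_{li})))$. Let $\kappa_j$ be a cutoff function of $\bar d_j$, equal to $1$ on $[0,\tau]$ and to $0$ beyond $2\tau$. On $\Sigma\times\Sigma^{dm}$ define
\[
g=b_1\cdot(\Lambda\kappa_1+\psi),\qquad h=b_0\cdot(\Lambda\kappa_0+\psi).
\]
These are tame. Indeed, expand $b_j$ and split each $\beta\circ d_j$ according to the squares of $\Gamma_j$. The resulting terms commute, and each is supported where some coordinate lies in a given square. By the law of large numbers, $\langle\kappa_j\rangle\to0$ as $m\to\infty$. So both means are at most $\eps$ for large $m$.

A trajectory $\gamma$ of $G^s$ lies either inside the support of $\kappa$ or outside it. In the first case $\kappa_0=\kappa_1=1$ along $\gamma$. In the second, $\psi$ is constant along $\gamma$ and bounds $\dot G_s$. Together with Step 2, this gives in all cases
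\[
\dot G_s(\gamma(1))\le\eps+g(\gamma(1))+h(\gamma(0)).
\]
This says that the path $s\mapsto e^{-sg}[G^s]e^{-sh}$ is generated by a Hamiltonian bounded above by $\eps$. Hence $[H']\le e^\eps e^ge^h$.
\end{proof}

\begin{lemma}\label{lem:many}
Let $H$ be a zero-mean Hamiltonian on $M\in\cN$, and let $a>\max\{0,c_\Sp(H)\}$. There is $r$ such that, for all large $k$, the inequality
\[
u_1\cdots u_k\le e^{ka}
\]
holds after stabilization by $\Sigma^{r+k}$. Here each $u_i$ is a copy of $[H]$ acting on one factor of a power of $M$, and the factors need not be distinct.
\end{lemma}
\begin{proof}
Choose $\eps>0$ with $a'=a-6\eps>\max\{0,c_\Sp(H)\}$. By Theorem~\ref{thm:tool}, Proposition~\ref{pro:sandwich} applies to $H-a'$. The $u_i$ commute with $e^g$ and $e^h$, so
\[
u_1u_2\cdots u_k\le e^{a'+3\eps}\,e^g\,(u_2\cdots u_k)\,e^h\le\dots\le e^{k(a'+3\eps)}e^{kg}e^{kh}.
\]
Now apply Lemma~\ref{lem:tame} to $g$ and $h$.
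\end{proof}

\subsection{Proofs of Theorems~\ref{thm:hofer} and~\ref{thm:powers}.}
\begin{proof}[Proof of Theorem~\ref{thm:hofer}]
By subadditivity, the limits defining $\rho_{st}$ and $\rho^+_{st}$ are infima over $k$. Lemma~\ref{lem:many}, applied to $\varphi^j$, gives $j\rho^+_{st}(\varphi)\le\max\{0,c_\Sp(\varphi^j)\}$ for all $j$. By (\ref{eq:lower}), $\rho_{st}^+(\varphi)\ge\limsup_k\max\{0,c_\Sp(\varphi^k)\}/k$. This proves the first formula, including the existence of the limit.

Now let $\varphi$ be generated by an autonomous zero-mean $H$. Put $a=\rho^+_{st}(\varphi)$ and $b=\rho_{st}^+(\varphi^{-1})$. Clearly $\rho_{st}(\varphi)\ge a+b$. For the converse, fix $\eps>0$. The argument above gives $k$ and $T$ with $e^{kH}\le e^{k(a+\eps)}$ on $P=M\times T$. So $e^{kH}=[G]$, where $G\le k(a+\eps)$, with equality near $t=0,1$.

The smooth loop $\ell_t=(\varphi^t_G)^{-1}\varphi_{kH}^t$ is trivial in $\cG(P)$. Its Hamiltonian $J$ satisfies $J_t(\ell_tx)\ge k\eps$ for $x$ in the set $O_+=\{H\ge a+2\eps\}$. Let $T'$ be a 2-torus with coordinates $q\in\R/\mathbb Z$ and $p\in\R/L\mathbb Z$, with $L$ large. The suspension
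\[
(x,q,p)\mapsto(\ell_qx,\ q,\ p+J_q(\ell_qx))
\]
is a Hamiltonian diffeomorphism of $P\times T'$, as one sees by suspending a contraction of the loop. It displaces $O_+\times\{p\in I\}$ for every short interval $I$. After enlarging $T$ and $L$, the same holds for $O_-=\{H\le-b-2\eps\}$.

Let $H_0$ be a function of $H$ which equals $H$ outside $O_+\cup O_-$ and takes values in $[-b-3\eps,a+3\eps]$. For a sieve $\sigma$, write on $P\times T'\times\Sigma$
\[
H=(1-\sigma)H_0+w,\qquad w=(H-H_0)+\sigma H_0.
\]
The two terms commute. A partition of unity in $p$ shows that $w$ is tame, and $|\langle w\rangle|<\eps$ for a suitable sieve. The first term has oscillation at most $a+b+6\eps$. By Lemma~\ref{lem:tame}, $\rho_{st}(\varphi)\le a+b+8\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
The left limit $\lambda$ exists by subadditivity. By (\ref{eq:lower}), it is at least the upper limit of the right side.

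Two integral linear forms on $M$ with non-zero Poisson bracket define a Poisson homomorphism onto a 2-torus $\Sigma$. Let $a>\max\{0,c_\Sp(\varphi)\}$, and take $r,k$ from Lemma~\ref{lem:many}. For $n\ge2k+r$, divide the factors of $M^n$ into blocks of size $k$ and a remainder. For each block, pull the inequality of the lemma back by a Poisson map $M^n\to M^k\times\Sigma^{r+k}$, using factors outside the block for the copies of $\Sigma$.

Multiplying these inequalities gives $\rho^+(\varphi^{\times n})\le na+O(1)$. Hence $\lambda\le\max\{0,c_\Sp(\varphi)\}$. Applying this to $\varphi^{\times j}$ gives $j\lambda\le\max\{0,c_\Sp(\varphi^{\times j})\}$ for every $j$, which completes the proof.
\end{proof}

\appendix
\section{The space of paths as a cotangent bundle.}
\begin{prop}\label{pro:kahler}
For $M\in\cN$, there is a symplectomorphism $W\to T^*M$ which is the identity from $\Delta$ to the zero section.
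\end{prop}
\begin{proof}
We adapt the argument of \cite{McD1}. The manifold $W$ covers $\overline M\times M$. It is complete, K\"ahler and non-positively curved, and $\Delta$ is a compact totally geodesic Lagrangian whose normal exponential map is a diffeomorphism. Let $r$ be the distance to $\Delta$, and put $\phi=r^2/2$, $\lambda_1=-d\phi\circ J$ and $\Omega_1=d\lambda_1$.

By the second variation formula, $\mathrm{Hess}\,\phi(v,v)$ is at least the squared distance from $v$ to the parallel transport of $T\Delta$ along the normal geodesic. That subspace is Lagrangian, so
\[
\Omega_1(v,Jv)=\mathrm{Hess}\,\phi(v,v)+\mathrm{Hess}\,\phi(Jv,Jv)\ge|v|^2,
\]
with equality along $\Delta$.

Let $\lambda_0$ be the primitive of $\Omega$ given by the radial contraction onto $\Delta$. The norms of the corresponding Jacobi fields are non-decreasing, so $|\lambda_0|\le r$. Also $|\lambda_1|=r$. All the metrics associated with $(1-t)\Omega+t\Omega_1$ dominate the original one. Hence the Moser vector field of $\lambda_1-\lambda_0$ has length at most $2r$. It is complete and vanishes on $\Delta$, so it identifies $\Omega$ with $\Omega_1$.

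The Liouville field of $\lambda_1$ is the $\Omega_1$-gradient of $\phi$. It has length at most $r$, so it is complete, and its backward flow contracts $W$ to $\Delta$. In a Weinstein chart with fibers normal to $\Delta$, the form $\lambda_1$ differs from the canonical Liouville form by $df$, with $f=O(r^3)$. Subtract $d(\chi f)$, for a cutoff function $\chi$ supported in a thin neighborhood of $\Delta$. This changes the field by $O(r^2)$ there, so it still increases $\phi$ off $\Delta$, and it is now canonical near $\Delta$. The two Liouville flows extend the chart to the required symplectomorphism.
\end{proof}

\end{document}
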